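# Theta invariants and the isotopy and deformation classes of symplectic forms

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the space of all symplectic forms on the four-torus has infinitely many components. We also prove that every closed symplectic 4-manifold finitely covered by an aspherical surface bundle with symplectic fibres carries infinitely many cohomologous, pairwise non-isotopic symplectic forms. This includes surfaces of general type. The obstruction is an elementary version of Watanabe's equivariant theta invariant.

## 1. Introduction

Two symplectic forms on a closed manifold are *isotopic* if they are joined by a path of cohomologous symplectic forms. They are *deformation equivalent* if they are joined by any path of symplectic forms. Neither relation allows pulling back by a diffeomorphism. The uniqueness problem asks whether cohomologous symplectic forms on a given closed 4-manifold must be isotopic, or at least deformation equivalent; see [Sa], [MS, Problem 2] and [LN, §1.2].

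The best previous results on closed 4-manifolds are the following.

- Lin, Wu, Xie and Zhang [LWXZ] found infinitely many cohomologous, non-isotopic forms on irrational ruled surfaces.
- Lou and Zhang [LZ] found infinitely many non-isotopic forms in every class of positive square on $T^4$. They also found two on certain bielliptic surfaces. Their argument uses the translations of the torus and keeps the cohomology class fixed.
- When $b^+=1$, cohomologous deformation equivalent forms are isotopic ([M2], [LL, Proposition 4.11]). So the examples with $b^+=1$ are also deformation inequivalent.

The inequivalent forms of McMullen and Taubes [MT] are distinguished by their Chern classes, which cannot distinguish cohomologous forms [Sa].

As far as I know, two cases remained open. No non-isotopic cohomologous forms were known in positive Kodaira dimension. No deformation inequivalent cohomologous forms were known when $b^+>1$; in particular, it was unknown whether the space of symplectic forms on the oriented $T^4$ is connected. We settle both.

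Call a closed connected symplectic 4-manifold *virtually fibred* if some finite cover is a smooth bundle over a closed surface of positive genus whose fibres are symplectic surfaces of positive genus.

**Theorem A.** *Let $(M,\omega)$ be virtually fibred. There is a free abelian subgroup $\mathcal G\subset\mathrm{Diff}(M)$ of infinite rank, consisting of maps homotopic to the identity, in which no nontrivial element is isotopic to a symplectomorphism, even through homeomorphisms. The forms $\varphi^*\omega$, $\varphi\in\mathcal G$, are cohomologous and pairwise non-isotopic.*

**Theorem B.** *Let $(M,\omega)$ be $T^4$ with a constant symplectic form, or the product of $T^2$ and a closed surface of genus at least two with a product form. Then $\mathcal G$ can be chosen so that the forms $\varphi^*\omega$ are pairwise not deformation equivalent. In particular, the space of symplectic forms on $T^4$ has infinitely many components.*

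Theorem A and the result quoted above for $b^+=1$ give the following.

**Corollary C.** *Every Kähler class on a product of curves of positive genus, on a free quotient of such a product, or on a Kodaira fibration contains infinitely many non-isotopic symplectic forms. On every bielliptic surface, and on Beauville's surface of general type with $p_g=q=0$, these forms are pairwise not deformation equivalent.*

All our forms are diffeomorphic to $\omega$. We make no claim about uniqueness up to diffeomorphism.

**Method.** Watanabe [Wa], following Kontsevich, Marché and Lescop, detects diffeomorphisms by intersecting three codimension-three chains in a cover of the two-point configuration space and recording the deck transformations involved. We use three explicit chains of this kind, built from a flow. The resulting invariant makes sense for maps that are merely injective on flow lines. This flexibility allows holomorphic spheres to prove that it vanishes on symplectomorphisms.

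Our examples are barbell diffeomorphisms of Budney and Gabai, a class that includes Watanabe's theta surgeries [BG, Ko]. Scanning by lines and linking the loci of aligned points are also ideas from [BG]. We compute the invariant directly and need no comparison with the invariants of those papers. The symplectic arguments use rulings and inflation, in the spirit of [LM, HI, LWXZ].

Throughout, $S^1=\mathbb R/\mathbb Z$. Intersection and linking numbers are homological and are computed after small perturbations.

## 2. The invariant

Let a discrete group $Z$ act freely and properly on an oriented 4-manifold $U$, preserving orientation. Suppose $U$ has a free smooth $\mathbb R$-action $y\mapsto y+s$ that commutes with $Z$, and that $y\mapsto y+1$ is an element $\gamma\in Z$. Put $Y=U/Z$. For integers $j,k$, define subsets of $U\times U$ by
$$\Delta_j=\{(x,x+j)\},\qquad Q_k=\{(x,x+\nu):k<\nu<k+1\}.$$
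Each $Q_k$ has codimension three and is oriented by $(x,\nu)$. Its frontier consists of the two lifts $\Delta_k,\Delta_{k+1}$ of the diagonal.

A *chord map* is a continuous $Z$-equivariant map $\Psi:U\times[0,1]\to U\times U$ such that

1. $\Psi(U\times\{j\})\subset\Delta_j$ for $j=0,1$;
2. $\Psi$ misses $\Delta_j$ for every other integer $j$.

A continuous equivariant map $f:U\to U$ that is injective on each $\mathbb R$-orbit gives a chord map
$$\Psi_f(y,\mu)=(f(y),f(y+\mu)).$$
A chord map, or a homotopy of chord maps, is *compactly supported* if it equals $\Psi_{\rm id}$ over the complement of a compact subset of $Y$.

Let $\Psi$ be compactly supported and let $k\le-2$. The sets $\Psi^{-1}(Q_k)/Z$ are disjoint compact subsets of the 5-manifold $Y\times(0,1)$. After a small perturbation they are closed oriented surfaces $\Sigma_k$. For $n\ge1$ put
$$\lambda_n(\Psi)=\operatorname{lk}(\Sigma_{-40n-1},\Sigma_{-50n}),$$
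whenever both surfaces are null-homologous.

**Lemma 2.1.** *If there is a compactly supported homotopy of chord maps from $\Psi_{\rm id}$ to $\Psi$, then $\lambda_n(\Psi)=0$.*

*Proof.* The map $\Psi_{\rm id}$ misses both $Q_k$ involved. So the two surfaces, placed at level $1$, bound disjoint compact 3-manifolds in $Y\times(0,1)\times[0,1]$. In particular they are null-homologous.

Cap these manifolds off by null-homologies pushed to two different levels above $1$. The resulting 3-cycles in $Y\times(0,1)\times\mathbb R$ have intersection number $\pm\lambda_n(\Psi)$. They can be translated apart in the last coordinate, so this number is zero. ∎

**Lemma 2.2.** *Reversing the $\mathbb R$-action does not change $\lambda_n(\Psi_f)$.*

*Proof.* For the reversed action, the surfaces are defined by $f(y-\mu)=f(y)-\nu$. With $y'=y-\mu$, this reads $f(y'+\mu)=f(y')+\nu$. The substitution $(y,\mu)\mapsto(y',\mu)$ preserves orientation. So do the interchange of the factors of $U\times U$ and the substitution $(x,\nu)\mapsto(x-\nu,\nu)$. Thus the oriented surfaces correspond. ∎

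## 3. Computation on barbells

In this section $U=\mathbb R^3\times\mathbb R$ and $Z=\mathbb Z$. Both actions translate the last coordinate $r$, which we call vertical.

A compactly supported diffeomorphism $\delta$ of $\mathbb R^3\times S^1$ has a lift $\tilde\delta$ that is the identity far from the vertical axis. Put $\lambda_n(\delta)=\lambda_n(\Psi_{\tilde\delta})$. This is defined because $H_2(Y)=0$. It is additive for diffeomorphisms supported in disjoint sets of the form $(\text{ball})\times S^1$, since the surfaces arising over each such set bound there.

### The model

Fix $n\ge1$, and put $p=10n$, $q=50n$ and $\varepsilon=1/100$. Choose disjoint solid cylinders $P_1,P_2\subset\mathbb R^3$. Give each coordinates $(a,w)\in\mathbb R^2\times\mathbb R$ with $|a|\le3$ and $|w|\le1$. Let $O_i\subset P_i$ be the core $|a|\le1$. The two *cuffs* are
$$N_i=\{(a,w,r):(a,w)\in P_i,\ \ 2\le\max(|a|,|r|/\varepsilon)\le3\}\cong S^2\times D^2 .$$

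Choose a thickened arc in $\mathbb R^3$ that starts on the side wall of $P_1$, runs through $O_1$, then runs through $O_2$, and ends on the side wall of $P_2$. It should meet $P_1\cup P_2$ exactly in $O_1$, $O_2$ and its two end discs. Choose a smooth function $h$ on it that equals $0$ near both ends, $p$ on $O_1$ and $q$ on $O_2$.

The *bar* is the set of points over this thickened arc with $|r-h|\le\varepsilon$. Let $A_i$ be its part over $O_i$. Put
$$V=N_1\cup\text{bar}\cup N_2\cong(S^2\times D^2)\,\natural\,(S^2\times D^2).$$
Corners play no role. The integer translates of $V$ are disjoint, so $V$ embeds in $\mathbb R^3\times S^1$.

Put $J_1=[2\varepsilon,3\varepsilon]$ and $J_2=-J_1$, and define
$$D_i=N_i\cap\{a=0,\ r\in J_i\},\qquad m_i=A_i\cap\{w=0\}.$$
Thus $D_i$ is a normal disc of the $i$-th cuff, and $m_i$ is a 3-ball separating $V$.

**Proposition 3.1.** *Let $\beta$ be a diffeomorphism of $V$ that is the identity near $\partial V$, and let $\delta$ be its extension by the identity to $\mathbb R^3\times S^1$. Then $\lambda_m(\delta)=0$ for $m\ne n$, and*
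$$\lambda_n(\delta)=\pm\, D_1\cdot\beta(D_2).$$

*Proof.* **Step 1: possible heights.** Let $\mathcal D=\{0,\pm p,\pm q\}$. If $z,z'\in V$ lie on one vertical line, then $r(z')-r(z)$ is within $6\varepsilon$ of a unique $d(z,z')\in\mathcal D$. The value is $p$ exactly when $(z,z')\in N_1\times A_1$. It is $q$ exactly when $(z,z')\in N_2\times A_2$.

Suppose $x'=x+\mu$ with $0<\mu<1$, and $\tilde\delta x'=\tilde\delta x+\nu$. If $x,x'$ are integer translates of $z,z'\in V$, then $\nu-\mu$ is within $12\varepsilon$ of
$$d(\beta z,\beta z')-d(z,z').\tag{1}$$
Otherwise one of the two points is fixed and the other moves vertically, so $\nu-\mu$ is within $6\varepsilon$ of an element of $\mathcal D$.

We have $\mathcal D-\mathcal D=10n\{0,\pm1,\pm2,\pm4,\pm5,\pm6,\pm10\}$. So both loci defining $\lambda_m$ can be nonempty only if $4m/n$ and $5m/n$ both lie in $\{1,2,4,5,6,10\}$. This forces $m=n$.

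**Step 2: localization.** Put $k=p-q-1$ and $l=-q$, so that $\lambda_n=\operatorname{lk}(\Sigma_k,\Sigma_l)$. Since $p-q\notin\mathcal D$, at a point of $\Sigma_k$ both $x$ and $x'$ lie in translates of $V$. By (1), the pair $(d(z,z'),d(\beta z,\beta z'))$ is either $(q,p)$ or $(-p,-q)$.

The pairs with $d(z,z')=-p$ form two 5-balls in $Y\times(0,1)$. These balls miss $\Sigma_l$, because $-p-q\notin\mathcal D$. The part of $\Sigma_k$ in them therefore contributes nothing to the linking number.

For $i=1,2$ and $0\le s\le1$, define a 5-ball in $N_i\times A_i$ by
$$E_i^s=\big\{\big((sa,w,r),(a,sw,r')\big):\ |a|\le1,\ |w|\le1,\ r\in J_i,\ |r'-h(O_i)|\le\varepsilon\big\}.$$
The points of $E_i^1$ are vertically aligned pairs, while $E_i^0=D_i\times m_i$.

Consider the remaining case $(q,p)$. If $z$ is in the upper half of $N_2$, then $(x,x')=(z,z'-q+1)$ up to translation. This gives $\nu>p-q$, so the pair is not in $\Sigma_k$. Hence $(z,z')\in E_2^1$.

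Identify $E_2^1$ with a ball in $Y\times(0,1)$ by $(x,x')=(z,z'-q)$, and write $\hat\beta=\beta\times\beta$. On this ball $\nu=r(\beta z')-r(\beta z)-q$. So within it
$$\Sigma_k=\hat\beta^{-1}(E_1^1),\qquad \Sigma_l=\hat\beta^{-1}(G),\qquad G=\{(z,z+t)\in V\times V:0<t<1\}.$$

**Step 3: a bounding chain.** Let $V_i$ consist of $N_i$ and the part of the bar from $N_i$ up to and including $A_i$. The sets $V_1$ and $V_2$ are disjoint. Let $\partial_i\subset V_i\times V_i$ be the set of pairs with a coordinate in $\partial V$. Then $\partial E_i^s\subset\partial_i$. Since $\beta$ fixes $\partial V$,
$$\hat\beta(\partial_2)\cap(V_1\times V_1)=\emptyset,\qquad \hat\beta(V_2\times V_2)\cap\partial_1=\emptyset.\tag{2}$$

Let $V'$ be the closed side of $m_1$ that contains $N_1$. The 6-chain
$$K=\Big(\bigcup_sE_1^s\Big)\cup(D_1\times V')\subset V_1\times V_1$$
has boundary $\pm E_1^1$ modulo $\partial_1$. By (2), its pullback under $\hat\beta$ is a 3-chain in the interior of $E_2^1$ that bounds the part of $\Sigma_k$ there.

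The balls $E_1^s$ miss $G$. The set $D_1\times V'$ meets $G$ transversely in
$$R=\{(z,z')\in D_1\times D_1:\ z'\text{ is vertically above }z\}.$$
Thus $\lambda_n(\delta)=\pm\,\hat\beta(E_2^1)\cdot R$.

**Step 4: evaluation.** The boundary of $R$ lies in the union of $\partial_1$ and the diagonal. Every $\hat\beta(E_2^s)$ misses this union, and its boundary misses $R$ by (2). We may therefore deform $s$ to $0$, which gives
$$\lambda_n(\delta)=\pm(\beta D_2\times\beta m_2)\cdot R.$$
The fibre of $R\to D_1$ over $z$ is the vertical arc $\alpha_z$ from $z$ to the top edge of $D_1$. If $z\in D_1\cap\beta D_2$, then $\beta^{-1}\alpha_z$ runs from $D_2$ to $\partial D_1$. It crosses the separating ball $m_2$ algebraically once, in a direction independent of $z$. Summing over $z$ with signs proves the formula. ∎

### The barbell map

We recall the construction from [BG]. View $V$ as $D^4$ minus neighbourhoods of two parallel arcs $I_1,I_2$, with $D_i$ the remaining part of a half-disc joining $I_i$ to $\partial D^4$. Sweep $I_2$ once over a meridian sphere of $I_1$. Extend this to an isotopy of $D^4$ that fixes neighbourhoods of $I_1$ and of the boundary, and that returns a neighbourhood of $I_2$ identically. The final map restricts to a diffeomorphism $\beta$ of $V$.

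The trace of the second half-disc shows that the cycle $\beta(D_2)-D_2$ links $I_1$ once. So $D_1\cdot\beta(D_2)=\pm1$. The map $\beta$ acts trivially on $H_2(V)$, which is carried by $\partial V$. Hence $D_1\cdot\beta^c(D_2)=\pm c$ for every integer $c$.

Place the models for $n=1,2,\dots$ over disjoint balls in $\operatorname{int}D^3$. Let $\delta_n$ be the resulting barbell diffeomorphisms, and let $\mathcal G_0$ be the group they generate. They commute, and
$$\lambda_n\Big(\prod_m\delta_m^{c_m}\Big)=\pm c_n.\tag{3}$$
In particular $\mathcal G_0$ is free abelian of infinite rank.

**Lemma 3.2.** *Let $\rho(z,r)=(\rho_rz,r)$, where $\rho_r$ is a loop in $SO(3)$. For $\delta\in\mathcal G_0$, the map $\rho\delta\rho^{-1}$ is isotopic to $\delta$ with compact support in $\operatorname{int}D^3\times S^1$.*

*Proof.* It suffices to treat $\delta_n$. Its support lies in the image of the bar and the two balls $P_i\times[-3\varepsilon,3\varepsilon]$. This image is a thickened graph whose cycles all have even winding number, because $p$ and $q$ are even.

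By general position, an embedding of a thickened graph in a 4-manifold is determined up to isotopy by the homotopy class of the induced map from the graph to the frame bundle. The twist $\rho$ changes the framing along a cycle by its winding number times $[\rho_r]\in\mathbb Z/2$. So $\rho$ restricted to the thickened graph is isotopic to the inclusion. ∎

## 4. An obstruction on closed manifolds

Let $M$ be a closed oriented 4-manifold. Suppose it has a finite regular cover $M'$ that is an oriented bundle $F\to M'\to B$ of closed connected surfaces of positive genus. Let $U$ be the universal cover and put $\Gamma=\pi_1M'$.

Fix $1\ne\gamma\in\pi_1F$ that is not a proper power. Since $\pi_1B$ is torsion-free, an element of $\Gamma$ with a nonzero power in $\langle\gamma\rangle$ lies in $\pi_1F$, and hence in $\langle\gamma\rangle$. Let $Z$ be the centralizer of $\gamma$ in $\Gamma$, and put $Y=U/Z$.

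Choose a smooth family of hyperbolic or flat metrics on the fibres of $M'$. On each fibre plane in $U$, the element $\gamma$ is the time-one map of a unique one-parameter group of translations. This defines an $\mathbb R$-action as in Section 2. It descends to a free circle action on $Y$, since $\gamma$ is not a proper power.

Let $d$ be the distance on $U$ given by a metric lifted from $M$.

**Lemma 4.1.** *For every $C$, the points $y$ satisfying $d(y,y+s)\le C$ for some $|s|\ge1$ lie over a compact subset of $Y$.*

*Proof.* By cocompactness, the distance from $y$ to $y+s$ within their fibre is bounded in terms of $C$. This distance increases with $|s|$, so $d(y,\gamma y)$ is bounded. Write $y=gy_0$ with $g\in\Gamma$ and $y_0$ in a compact fundamental domain. Then $g^{-1}\gamma g$ lies in a finite set, so $g$ lies in one of finitely many cosets of $Z$. ∎

Let $\mathcal E(\Gamma)$ be the space of continuous $\Gamma$-equivariant maps $U\to U$ that are injective on each $\mathbb R$-orbit.

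Choose an orientation-preserving embedding $D^3\times S^1\to M$ whose core represents $\gamma$. Let $\mathcal G\subset\mathrm{Diff}(M)$ be the image of $\mathcal G_0$ under extension by the identity. Each $\varphi\in\mathcal G$ is homotopic to the identity by straight lines in the tube coordinates. Lifting this homotopy gives an equivariant lift $\tilde\varphi$.

**Theorem 4.2.** *If $1\ne\varphi\in\mathcal G$, then $\tilde\varphi$ is not joined to the identity by a path in $\mathcal E(\Gamma)$.*

*Proof.* Let $\varphi$ come from $\delta\in\mathcal G_0$, and suppose there is such a path.

The preimage of the tube in $U$ is a locally finite disjoint union of tubes $T\cong D^3\times\mathbb R$. Unit translation in $T$ is given by an element $\gamma_T\in\Gamma$ that is conjugate to $\gamma$ in $\pi_1M$. Call $T$ *principal* if $\gamma_T=\gamma^{\pm1}$.

If $\gamma^jT=T$ for some $j\ne0$, then $\gamma^j$ is a power of $\gamma_T$, so $\gamma_T$ is a power of $\gamma$. Like $\gamma$, it is not a proper power in $\Gamma$. Hence $T$ is principal.

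By Lemma 4.1, the principal tubes project to a finite number $N\ge1$ of disjoint copies of $D^3\times S^1$ in $Y$. Let $\varphi_0$ equal $\tilde\varphi$ on the principal tubes and the identity elsewhere. Then $\Psi_{\varphi_0}$ is compactly supported.

**Step 1: removing the other tubes.** For each nonprincipal $T$, choose a continuous map $c_T$ from $U$ to the core of $T$, in such a way that
$$c_T(\gamma y)=c_T(y),\qquad c_{zT}(zy)=z\,c_T(y)\quad(z\in Z).$$
To do this, take one $T$ from each $Z$-orbit. Its stabilizer in $Z$ meets $\langle\gamma\rangle$ trivially, so it acts freely and properly on $U/\langle\gamma\rangle$. It acts on the core by translations. A partition of unity gives an equivariant map from $U/\langle\gamma\rangle$ to the core, and we transport this map by $Z$.

For $0<t\le1$, define a homeomorphism $h_t^y$ of $U$ as follows. On a nonprincipal tube $T$, conjugate $\tilde\varphi|_T$ by the dilation with factor $t$ and centre $c_T(y)$, and extend by the identity. Elsewhere use $\varphi_0$. Put $h^y_0=\varphi_0$.

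This family is continuous and has uniformly bounded displacement. It satisfies $h_t^{zy}=zh_t^yz^{-1}$ and $h_t^{\gamma y}=h_t^y$, so each $h_t^y$ commutes with $\gamma$. Therefore
$$(y,\mu)\longmapsto\big(h_t^y(y),\,h_t^y(y+\mu)\big)$$
is a homotopy of chord maps from $\Psi_{\varphi_0}$ to $\Psi_{\tilde\varphi}$.

Combining it with the assumed path gives a homotopy $\Psi_t$ of chord maps from $\Psi_{\rm id}$ to $\Psi_{\varphi_0}$. It stays at bounded distance from $\Psi_{\rm id}$.

**Step 2: cutting off.** Since $U$ is contractible and $\Gamma$ acts freely, there is a continuous equivariant map $\kappa:U\times U\times[0,1]\to U$ with
$$\kappa(x,x',0)=x,\qquad\kappa(x,x',1)=x',\qquad\kappa(x,x,s)=x.$$
By cocompactness, $d(x,\kappa(x,x',s))$ is bounded in terms of $d(x,x')$.

For a compactly supported function $\chi:Y\to[0,1]$, replace $\Psi_t$ by $\kappa(\Psi_{\rm id},\Psi_t,\chi(y))$, applying $\kappa$ to each of the two components. The first condition for a chord map is preserved, by equivariance. The new maps stay within a distance $C$ of $\Psi_{\rm id}$, with $C$ independent of $\chi$.

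If a new map sends $(y,\mu)$ into $\Delta_j$ with $j\ne0,1$, then $d(y+\mu,y+j)\le2C$ and $|j-\mu|\ge1$. By Lemma 4.1, $y$ then lies over a fixed compact set. Take $\chi=1$ on this set and on the support of $\Psi_{\varphi_0}$. We obtain a compactly supported homotopy of chord maps with the same endpoints. By Lemma 2.1 and isotopy extension, $\lambda_n$ vanishes on $\varphi_0$ and on every map obtained from it by a compactly supported isotopy in $Y$.

**Step 3: evaluation.** In $Y$, the map $\varphi_0$ consists of $N$ copies of $\delta$. The core of each tube is homotopic to a circle orbit or to its reverse. Homotopic links of circles in a 4-manifold are isotopic. By uniqueness of tubular neighbourhoods and Lemma 3.2, we may therefore assume that each tube is invariant and carries the standard circle action or its reverse.

All the tubes are positively oriented, and the surfaces over each tube bound there. By Lemma 2.2, the total linking number is $N\lambda_n(\delta)$. So $\lambda_n(\delta)=0$ for all $n$, and (3) gives $\delta=1$. This is a contradiction. ∎

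## 5. Families of symplectic surfaces

We use three standard facts.

- **Rulings** ([M1]; see also [HI, Proposition 4.1]). Consider a symplectic $S^2$-bundle, with symplectic fibres, over a closed surface of positive genus. For every tame $J$, the $J$-holomorphic spheres in the fibre class are the fibres of a smooth $S^2$-bundle that depends smoothly on $J$.
- **Surface diffeomorphisms** [EE]. For a closed oriented surface $F$ of positive genus, the group of diffeomorphisms of $\tilde F$ commuting with $\pi_1F$ is contractible.
- **Moser's argument with linear growth.** On a complete Riemannian manifold, suppose the symplectic forms $\eta_t$ have uniformly bounded inverses and $\dot\eta_t$ has primitives of uniformly linear growth. Then the Moser vector field has linear growth, so its flow exists.

Let $\sigma$ be an area form on $F$, and put $\Omega=\sigma+dx\wedge dy$ on $F\times\mathbb R^2$. Let $\mathcal S$ be the space of $\pi_1F$-equivariant maps $\tilde F\to\tilde F\times\mathbb R^2$ that descend to smooth embeddings $u$ with $u^*\Omega>0$. Give it the $C^\infty$ topology.

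**Proposition 5.1.** *The space $\mathcal S$ is weakly contractible.*

*Proof.* It is nonempty. Let $D$ be a disc of positive dimension and let $u_z$, $z\in\partial D$, be a smooth family in $\mathcal S$.

Choose a smooth family of $\Omega$-tame almost complex structures $J_z$ for which $u_z(F)$ is holomorphic. Take them equal to a fixed product structure on $F\times\mathbb C$ outside a compact set. By contractibility of the space of such tame structures, extend the family to $z\in D$. The $J_z$ extend to $F\times\mathbb{CP}^1$, where they are tamed by a product form that equals $\Omega$ on a large compact set.

By positivity of intersections, $F\times\{\infty\}$ is a section of the $J_z$-ruling. We obtain projections $p_z:F\times\mathbb{CP}^1\to F$ that are the identity on this section, and hence have preferred equivariant lifts. On $F\times\mathbb R^2$ their fibres are planes on which $\Omega$ is positive.

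For $z\in\partial D$, the surface $u_z(F)$ is also a section, so $p_zu_z$ is an orientation-preserving diffeomorphism. By [EE], this family of diffeomorphisms extends over $D$, together with its lifts. The fibres of $p_z$ in $F\times\mathbb R^2$ are contractible. So $u_z$ and its lift also extend smoothly over $D$, with $p_zu_z$ always an orientation-preserving diffeomorphism.

Put
$$\Omega_{z,s}=\frac{\Omega+s\,p_z^*\sigma}{1+s},\qquad 0\le s\le s_0 .$$
These forms are bounded in the product metric, and $\Omega_{z,s}^2\ge\Omega^2/(1+s_0)^2$. So their inverses are bounded. For large $s_0$ we have $u_z^*\Omega_{z,s}>0$ whenever $z\in\partial D$ or $s=s_0$.

Next,
$$\partial_s\Omega_{z,s}=\frac{(p_z^*\sigma-\sigma)-dx\wedge dy}{(1+s)^2}.$$
The form $p_z^*\sigma-\sigma$ is exact on the closed manifold $F\times\mathbb{CP}^1$. It therefore has bounded primitives depending smoothly on $z$. The form $dx\wedge dy$ has a primitive of linear growth. Moser's argument gives diffeomorphisms $\Phi_{z,s}$ with $\Phi_{z,0}={\rm id}$ and $\Phi_{z,s}^*\Omega_{z,s}=\Omega$.

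The maps $\Phi_{z,s}^{-1}u_z$, for $(z,s)$ in the disc $(\partial D\times[0,s_0])\cup(D\times\{s_0\})$, give a null-homotopy in $\mathcal S$. ∎

Return to a bundle $F\to M'\to B$ as in Section 4. Call a symplectic form $\omega$ on $M'$ *split* if $\int_F\omega>0$ and the cover $X=U/\pi_1F$ is symplectomorphic to $(F\times\mathbb R^2,\Omega)$ for some $\sigma$. The fibres of $M'$ need not be symplectic. After composing with a surface diffeomorphism, we may assume that the symplectomorphism induces the identity on $\pi_1F$.

Let $\mathcal F(\omega)$ be the space of $\Gamma$-equivariant maps $U\to U$ whose restriction to each fibre plane descends to a positively oriented symplectic embedding into $X$. We require these embeddings to vary continuously in the $C^\infty$ topology. Such a map is injective on each fibre plane, so $\mathcal F(\omega)\subset\mathcal E(\Gamma)$.

**Corollary 5.2.** *If $\omega$ is split, then $\mathcal F(\omega)$ is nonempty and path connected. It therefore determines a path component $c(\omega)$ of $\mathcal E(\Gamma)$. This component is constant along any path of split forms.*

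*Proof.* The space $\mathcal F(\omega)$ is the space of sections of a locally trivial bundle over $B$ with fibre $\mathcal S$. So the first assertion follows from Proposition 5.1. By compactness of $M'$, an element of $\mathcal F(\omega)$ also lies in $\mathcal F(\omega')$ for every $\omega'$ close to $\omega$. This gives the last assertion. ∎

## 6. Proof of Theorem A

**Lemma 6.1.** *A symplectic form $\omega$ that is positive on the fibres of $M'$ is split.*

*Proof.* Let $\tau$ be the pullback of a constant-curvature area form on $B$, oriented and scaled so that $\omega^2\ge2\,\omega\wedge\tau>0$. Identify $(\tilde B,\tau)$ with the standard plane, and write $\tau=dR\wedge d\theta$ with $R=(x^2+y^2)/2$. Trivialize $X=F\times\mathbb R^2$ smoothly over this plane. Choose $\sigma$ so that $\Omega=\sigma+\tau$ is cohomologous to $\omega$ on $X$.

If $\iota_v\eta=-\xi$, then contracting the zero 5-form $dR\wedge\eta^2$ with $v$ gives
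$$dR(v)\,\eta^2=-2\,dR\wedge\xi\wedge\eta.\tag{4}$$
Let $\alpha=A(R)\,d\theta$, where $A$ is smooth, $A(0)=0$ and $A'\ge0$.

First let $\eta$ be either $\omega$ or $\Omega$. Then $(\eta+s\,d\alpha)^2\ge2(1+sA')\,\eta\wedge\tau>0$. By (4), the Moser trajectories for this path satisfy
$$-\frac{A}{1+sA'}\le\dot R\le0.$$
So $R$ is nonincreasing and $R+sA(R)$ is nondecreasing. Trajectories therefore stay in compact sets in both time directions. Hence $\eta$ and $\eta+d\alpha$ are symplectomorphic.

Next write $\omega-\Omega=d\xi$ and $\zeta_t=(1-t)\Omega+t\omega$. Then $\zeta_t\wedge\tau>0$ and
$$(\zeta_t+d\alpha)^2=\zeta_t^2+2A'\,\zeta_t\wedge\tau.$$
For the path $\zeta_t+d\alpha$, the right side of (4) is $-2\,dR\wedge\xi\wedge\zeta_t$, which does not depend on $A$. Choose the function $A'$ so large that the path is symplectic and $|dR(v)|\le1$. The Moser flow then exists, so $\Omega+d\alpha$ and $\omega+d\alpha$ are symplectomorphic. ∎

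*Proof of Theorem A.* Pass to a further finite cover so that $M'\to M$ is regular. The components of the lifted fibres again form a bundle of the required kind. Take $\mathcal G$ as in Section 4.

Suppose $\varphi\in\mathcal G$ is isotopic through homeomorphisms to a symplectomorphism $\psi$. The isotopy lifts to a path in $\mathcal E(\Gamma)$ from $\tilde\varphi$ to a lift $\tilde\psi$. Both $\tilde\psi$ and the identity lie in $\mathcal F(\omega)$, which is path connected by Lemma 6.1 and Corollary 5.2. Theorem 4.2 gives $\varphi=1$.

If $\varphi_1^*\omega$ and $\varphi_2^*\omega$ are isotopic, then Moser's theorem shows that $\varphi_1\varphi_2^{-1}$ is isotopic to a symplectomorphism. So $\varphi_1=\varphi_2$. ∎

## 7. Proof of Theorem B

It suffices to exclude a smooth path $\omega_t$ of symplectic forms from $\omega$ to $\varphi^*\omega$ when $1\ne\varphi\in\mathcal G$.

### Base of genus at least two

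Let $M'=M=T^2\times B$ and $F=T^2$. Along the path, the canonical class remains Poincaré dual to $(2g(B)-2)[F]$. Taubes [Ta] proved that when $b^+>1$, a nonzero canonical class is represented by a symplectic surface. Hence $\int_F\omega_t>0$. Rescale the forms so that this integral is constant.

By the Künneth formula, $\dot\omega_t$ is then a sum of three kinds of terms: an exact form, a multiple of the area form of $B$, and products of a closed 1-form on $T^2$ with a closed 1-form on $B$. Each has a primitive of at most linear growth on $X=T^2\times\mathbb H^2$. By Moser's argument, every $\omega_t$ is split.

Corollary 5.2 gives $c(\omega)=c(\varphi^*\omega)$. The first component contains the identity and the second contains $\tilde\varphi^{-1}$. This contradicts Theorem 4.2.

### The four-torus

On $T^4$, the area of any fixed fibre may pass through zero during a deformation. We therefore have to change fibrations along the path.

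Take $U=\mathbb R^4$ and $\gamma=e_1$, with $\mathbb R$ acting by translation along $e_1$. A *lattice* will mean a finite-index subgroup $\Gamma\subset\mathbb Z^4$ containing $e_1$. Write $f\sim f'$ if $f$ and $f'$ are joined by a path in some $\mathcal E(\Gamma)$. Theorem 4.2 applies to every cover $\mathbb R^4/\Gamma$, so
$$\tilde\varphi\not\sim{\rm id}\qquad\text{for }1\ne\varphi\in\mathcal G.\tag{5}$$

For a symplectic form $\omega$ on $\mathbb R^4$ that is invariant under a lattice, let $\bar\omega$ be the constant form in its cohomology class. Let $P$ be a rational plane containing $e_1$. Call $\omega$ *$P$-split* if it is split for the fibration of some $\mathbb R^4/\Gamma$ by suitably oriented tori parallel to $P$. It is then split for all smaller lattices, and Corollary 5.2 defines a $\sim$-class $c(\omega,P)$.

Call $\omega$ *straight* if $f^*\omega=\bar\omega$ for some diffeomorphism $f$ of $\mathbb R^4$ that commutes with a lattice. In that case $\omega$ is $P$-split whenever $\bar\omega|_P\ne0$, and $c(\omega,P)=[f]$. So for a straight form the class
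$$c(\omega):=[f]$$
depends on neither $f$ nor $P$.

**Proposition 7.1.** *Let $\omega_t$, $0\le t\le1$, be a smooth path of $\Gamma$-invariant symplectic forms, where $\omega_0=L$ is constant and rational. Suppose $\bar\omega_t|_\Lambda$ is independent of $t$ for a rational hyperplane $\Lambda$ containing $e_1$. Then:*

1. *every $\omega_t$ is $P$-split, for each rational plane $P$ with $e_1\in P\subset\Lambda$ and $L|_P\ne0$;*
2. *$\omega_1$ is straight.*

*Proof.* **Step 1: the cyclic cover.** Put $W=\mathbb R^4/(\Lambda\cap\Gamma)$, and let $s$ be a linear function with kernel $\Lambda$. We can write $\dot\omega_t=d(s\kappa_t+\xi_t)$, where $\kappa_t$ is a constant 1-form and $\xi_t$ is periodic. This primitive is defined on $W$ and has linear growth. So there is an isotopy $\Phi_t$ of $W$ with $\Phi_t^*\omega_t=L$. Lifting it to $\mathbb R^4/(P\cap\Gamma)$ proves the first assertion.

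The kernel of $L|_\Lambda$ is a rational line. Complete its primitive generator to a basis of $\Lambda\cap\Gamma$, and take the symplectic complement of the other two basis vectors. After rescaling $s$, this gives
$$(W,L)=(T^2\times\mathbb R\times S^1,\ \sigma+ds\wedge d\theta).$$

Let $\psi$ generate the deck group of $W\to\mathbb R^4/\Gamma$, and put $g=\Phi_1^{-1}\psi\Phi_1$. The maps $\Phi_t^{-1}\psi\Phi_t$ join $g$ to a translation through symplectomorphisms of $(W,L)$. So $g$ preserves each end of $W$, acts trivially on $\pi_1W$, and preserves the homotopy class of the constant trivialization of the canonical bundle.

Let $H=\{s=0\}$. Replacing $g$ by its inverse if necessary, choose $N$ with $g^NH\subset\{s>0\}$. The compact region $C$ between $H$ and $g^NH$ is a fundamental domain for $g^N$. The quotient $T=W/\langle g^N\rangle$ is symplectomorphic to $(\mathbb R^4/\Gamma_1,\omega_1)$, where $\Gamma_1=(\Lambda\cap\Gamma)+N\Gamma$ is a lattice.

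Near $H$ we have the circle action generated by $\partial_\theta$. Near $g^NH$ we have its conjugate by $g^N$. We shall extend these actions over $C$.

**Step 2: cutting gives a ruled surface.** Collapse the circle orbits in $\partial C$ by symplectic cutting [Le]. This gives a closed symplectic manifold $(\bar C,\eta)$ containing disjoint symplectic tori $S_0,S_1$ with trivial normal bundles.

The complement of $C$ in $W$ consists of two product ends, so $C\simeq T^3$. The two collapsed circles are homotopic in $C$. Hence $b_1(\bar C)=2$ and $\chi(\bar C)=0$.

The constant trivialization of the canonical bundle has a simple pole along $S_0$, as $d\zeta/\zeta$ does at either end of $\mathbb C^*$. Since $g$ preserves its homotopy class, the same holds along $S_1$. Therefore
$$c_1(\bar C)=\mathrm{PD}([S_0]+[S_1]),\qquad c_1(\bar C)\cdot[\eta]>0 .$$

By Liu and Ohta–Ono [Liu, OO], together with [M1], a closed symplectic 4-manifold with $c_1\cdot[\eta]>0$ is obtained by blowing up $\mathbb{CP}^2$ or an $S^2$-bundle with symplectic fibres. Given $b_1=2$ and $\chi=0$, the manifold $\bar C$ is an $S^2$-bundle over $T^2$.

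Take the ruling for a tame $J$ that makes $S_0$ and $S_1$ holomorphic. Each $S_i$ meets the fibres positively, and the two intersection numbers add up to $c_1(\text{fibre})=2$. So both tori are sections. They are disjoint and have square zero. We may thus identify $\bar C$ smoothly with $T^2\times S^2$, so that the $S_i$ are the sections through the poles and $\eta$ is positive on the sphere fibres.

**Step 3: the ruled surface is a symplectic product.** Let $a$ and $b$ be the $\eta$-areas of a section and a fibre. Let $\eta'$ be a rotation-invariant product form with these areas, and let $\sigma_1$ be an area form on $T^2$ of integral one. For $k(t)=k_0t(1-t)$ with $k_0$ large, the forms
$$\eta_t=(1-t)\eta+t\eta'+k(t)\sigma_1$$
are symplectic, because they are positive on the fibres. They are also positive on $S_0$ and $S_1$.

Choose a smooth family of $\eta_t$-symplectic product neighbourhoods $S_0\times D^2$ disjoint from $S_1$. On each, add a compactly supported nonnegative 2-form on $D^2$ of integral $k(t)b/a$. Then divide the whole form by $1+k(t)/a$. The result is a path of cohomologous symplectic forms from $\eta$ to $\eta'$ for which both sections remain symplectic.

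We may take the Moser primitives to vanish on the symplectic normal bundles of the $S_i$, by adding differentials of functions with prescribed normal derivatives. The Moser flow then preserves both sections. So $(\bar C,\eta,S_0,S_1)$ is symplectomorphic to the product with its two polar sections.

Near each $S_i$ we now have two Hamiltonian circle actions fixing $S_i$: the given action and rotation of $S^2$. The given moment maps have a minimum at $S_0$ and a maximum at $S_1$. So for the appropriate direction of rotation, the weights of the two actions agree at both sections.

Their linearizations correspond to two compatible complex structures on the normal bundle, and are therefore conjugate by a bundle automorphism homotopic to the identity. By the equivariant symplectic neighbourhood theorem and uniqueness of symplectic tubular neighbourhoods, the actions are conjugate by a germ that is symplectically isotopic to the identity relative to $S_i$. This isotopy has zero flux, so it is Hamiltonian and can be cut off. We may therefore assume that the two actions agree near both sections.

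**Step 4: linearization.** Undo the cuts and glue the ends of $C$. Rotation gives a free symplectic circle action on $T$ whose circle-valued moment map is a fibration.

The quotient $T/S^1$ is a $T^2$-bundle over this circle with abelian fundamental group, so it is a trivial bundle. The circle bundle $T\to T/S^1\cong T^3$ is also trivial, since $b_1(T)=4$. Hence $T$ has torus coordinates $(x_1,x_2,s,\theta)$ in which $\iota_{\partial_\theta}\omega_1=-ds$.

A 2-form with this contraction is nondegenerate exactly when its value on $(\partial_{x_1},\partial_{x_2})$ is nonzero. So the segment from $\omega_1$ to its average over all translations in these coordinates consists of cohomologous symplectic forms. Moser's theorem gives a diffeomorphism from a linear torus to $\mathbb R^4/\Gamma_1$ that pulls $\omega_1$ back to a constant form.

Precompose with a linear isomorphism so that this becomes a self-diffeomorphism of $\mathbb R^4/\Gamma_1$ inducing the identity on $\pi_1$. Its lift shows that $\omega_1$ is straight. ∎

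*End of the proof of Theorem B.* Suppose $\omega_t$ joins a constant form $L$ to $\varphi^*L$. Call a constant form *generic* if it is rational and is nonzero on $(e_1,e_m)$ for $m=2,3,4$. By deforming $L$ slightly at both ends of the path, we may assume that $L$ is generic.

Approximate the path $\bar\omega_t$, with its endpoints fixed, by a polygonal path whose vertices are generic and whose edges are parallel to coordinate forms $dx_i\wedge dx_j$. Add the small difference between the two paths to $\omega_t$. The forms remain symplectic, so we may assume that $\bar\omega_t$ is this polygonal path.

Consider an edge parallel to $dx_i\wedge dx_j$ with $i<j$. Put
$$\Lambda=\ker dx_j,\qquad P=\operatorname{span}(e_1,e_m),\quad m\notin\{1,j\}.$$
Along this edge, $\bar\omega_t|_\Lambda$ is constant and $\bar\omega_t|_P\ne0$.

Suppose the form at the start of the edge is straightened by $f$. Apply Proposition 7.1 to the path $f^*\omega_t$. It shows that the form at the end of the edge is straight, and that all forms along the edge are $P$-split for a common lattice. By Corollary 5.2, $c(\omega_t,P)$ is constant. So the forms at the two ends have the same class $c$.

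The first form $L$ is straight. Induction over the edges gives
$$[{\rm id}]=c(L)=c(\varphi^*L)=[\tilde\varphi^{-1}],$$
which contradicts (5). ∎
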